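\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\lt}{\tilde{\triangle}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\centerline{\bf ON THE J-FLOW IN ARBITRARY K\"AHLER CLASSES}
\centerline{\bf AND THE LOWER BOUNDEDNESS OF THE J-FUNCTIONAL}
\bigskip

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} We prove a sharp zero order estimate for the J-flow, with no hypothesis on the two K\"ahler classes: the minimum of the potential differs from an explicit linear function of time by $O(\log t)$. It follows that the J-functional is bounded below if and only if the classes are numerically semistable. In that case the potentials converge without renormalization, and the limit has at worst $\log\log$ singularities. Examples in every dimension $n\ge2$ show that both rates are attained.

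\section{Introduction}

Let $M$ be a connected compact complex manifold of dimension $n\ge 2$ with K\"ahler forms $\omega$ and $\chi_0$. Write $dd^c=\frac{\sqrt{-1}}{2}\partial\overline\partial$ and $\chi_\phi=\chi_0+dd^c\phi$, and let $\mathcal H$ be the set of smooth $\phi$ with $\chi_\phi>0$. The J-flow of Donaldson \cite{Do} and X.~X.~Chen \cite{C1} is
\begin{equation}\label{flow}
\frac{\partial\phi_t}{\partial t}=c-\frac{\omega\wedge\chi_{\phi_t}^{n-1}}{\chi_{\phi_t}^n},\qquad \phi_0=0,\qquad\text{where}\quad c=\frac{\int_M\omega\wedge\chi_0^{n-1}}{\int_M\chi_0^n}.
\end{equation}
It exists for all time \cite{C2}. Define the slope of an irreducible subvariety $V\subseteq M$ of dimension $p$, and the maximal slope, by
$$\mu(V)=p\,\frac{\int_V\omega\wedge\chi_0^{p-1}}{\int_V\chi_0^p},\qquad s=\sup_{V\subseteq M}\mu(V).$$
Points have slope $0$, and $nc=\mu(M)\le s<\infty$. The classes are \emph{semistable} if $s=nc$, and \emph{stable} if $\mu(V)<nc$ for all $V\neq M$.

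Weinkove \cite{W} proved smooth convergence of the flow when $nc\chi_0-(n-1)\omega>0$, and Song and Weinkove \cite{SW} found the optimal pointwise condition. By work of G.~Chen \cite{Ch}, Datar and Pingali \cite{DP} and Song \cite{So}, smooth convergence is equivalent to stability, as conjectured in \cite{LS}. In the semistable case, Murakami \cite{Mu} proved convergence as currents, and Fang and Ma \cite{FM} showed that the limit is smooth outside the proper subvarieties of slope $nc$, of which there are finitely many \cite{L1}. For arbitrary classes, Liu \cite{L2} proved a conjecture of Datar, Mete and Song \cite{DMS} and showed that $\phi_t$, minus its mean, converges smoothly outside an analytic set.

These results leave open the precise size of the potential near that set. Beyond the stable case, a uniform bound was obtained in \cite{FLSW} for $n=2$ and by Fu and Zhang \cite{FZ} in general, assuming that some K\"ahler form $\chi\in[\chi_0]$ satisfies $(nc\chi-(n-1)\omega)\wedge\chi^{n-2}\ge0$. We prove an estimate that needs no assumption. Let $d$ denote distance with respect to $\omega$, with $d(\cdot,\emptyset)=1$.

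\bigskip\noindent
{\bf Main Theorem.} {\it For any $\omega$ and $\chi_0$ there are a constant $C$ and a finite, possibly empty, union $\Sigma$ of proper subvarieties of slope $s$ such that, on $M\times[0,\infty)$,
\begin{equation}\label{main}
\phi_t\ \ge\ \Big(c-\frac sn\Big)t-C\log\Big(2+\min\big\{t,\,|\log d(\cdot,\Sigma)|\big\}\Big).
\end{equation}
Moreover,
\begin{equation}\label{main2}
-C\log(2+t)\ \le\ \min_M\phi_t-\Big(c-\frac sn\Big)t\ \le\ 0 .
\end{equation}}

Under the hypothesis of \cite{W} the classes are stable, so $\Sigma=\emptyset$ and (\ref{main}) is the uniform lower bound proved there.

The J-functional is defined on $\mathcal H$ by $J(0)=0$ and $\delta J=\int_M\delta\phi\,(\Lambda_{\chi_\phi}\omega-nc)\chi_\phi^n/n!$. When $\omega=-\mathrm{Ric}(\chi_0)$, it is the Mabuchi energy minus its entropy term \cite{C1}. It is coercive exactly in the stable case \cite{CS,Ch,So}. The Main Theorem gives the corresponding criterion for lower boundedness.

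\bigskip\noindent
{\bf Corollary.} {\it The following are equivalent:
\begin{enumerate}
\item[(i)] the classes are semistable;
\item[(ii)] $\|\phi_t\|_{C^0}\le C\log(2+t)$;
\item[(iii)] $J$ is bounded below on $\mathcal H$.
\end{enumerate}
If they hold, then $J(\phi_t)\to\inf_{\mathcal H}J$ and $\|\partial_t\phi_t\|_{C^0}\le C(\log t/t)^{1/2}$ for $t\ge2$. Furthermore, $\phi_t$ itself converges, smoothly outside an analytic set, to a solution $\phi_\infty$ of $\omega\wedge\chi^{n-1}=c\chi^n$ of full mass, with
$$-C\log\big(2+|\log d(\cdot,\Sigma)|\big)\le\phi_\infty\le C,$$
and $\int|\phi_t-\phi_\infty|^q(\chi_{\phi_t}^n+\chi_{\phi_\infty}^n)\to0$ for every $1\le q<\infty$.}
\bigskip

Both rates are optimal. In every dimension $n\ge2$ we give a semistable example in which $\min\phi_t$ decreases like $-\log t$ and $\phi_\infty$ has a $\log\log$ pole. In particular, the uniform bounds of \cite{FLSW,FZ} do not extend to all semistable classes.

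We prove (\ref{main}) by constructing potentials with $\Lambda_\chi\omega\le s+C/R$ and oscillation $O(\log R)$. As in \cite{DePa,Ch,So}, we use induction over subvarieties. The difficulty is that a subvariety of slope $s$ leaves no room for error, and the potentials on two such subvarieties need not agree where they meet. We match them by solving a penalized obstacle problem, at a cost controlled by an energy estimate (Lemma \ref{energy}).

Section 2 constructs singular subsolutions, and section 3 contains the estimates for the obstacle problem. The Main Theorem is proved in section 4 and the Corollary in section 5. The examples are in section 6. Liu's convergence theorem is used only for the assertions about $\phi_\infty$.

Constants $C,C_0,C_1,\dots$, and those implicit in $O(1)$ and $\asymp$, are independent of $t$ and of the parameters $R,S$. The letters $R$ and $S$ denote powers of $2$.

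\section{Singular subsolutions}

For a positive $(1,1)$-form $\chi$ in dimension $p$, let $\nu_1\ge\dots\ge\nu_p\ge0$ be the eigenvalues of $\omega$ with respect to $\chi$, and put
$$Q(\chi)=\Lambda_\chi\omega=\nu_1+\dots+\nu_p,\qquad P(\chi)=\nu_1+\dots+\nu_{p-1}.$$
Both are convex and decreasing in $\chi$, and convex and increasing in the inverse matrix of $\chi$. Restriction to a subspace decreases $Q$, and $P$ is the maximum of $Q$ over hyperplanes.

A continuous function $u$ on a locally closed complex submanifold of $M$ is an \emph{$a$-subsolution} if at each point it is touched from below by a smooth $u'$ with $\chi_{u'}>0$ and $Q(\chi_{u'})\le a$ at that point. This property is preserved by finite maxima and by restriction. A convex combination of subsolutions is a subsolution for the same combination of the constants. Since $\chi_{u'}\ge\omega/a$, adding a smooth $f$ with $dd^cf\ge-\tau\omega$, for small $\tau$, increases $a$ by $O(\tau)$.

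For an analytic set $W\subsetneq M$, let $x_W:M\to[3,\infty]$ be a function, smooth off $W$, with
$$x_W\asymp1+|\log d(\cdot,W)|,\qquad dd^cx_W\le C\omega,\qquad|\nabla^kx_W|\le e^{C_kx_W}.$$
One can take $C-\log\sum\theta_i^2|f_{ik}|^2$, with cut-off functions $\theta_i$ and local generators $f_{ik}$ of the ideal of $W$; see \cite[Lemma 2.1]{DePa} and use the \L ojasiewicz inequality. Put $x_M=\infty$. A smooth function on a submanifold is \emph{$\ell$-moderate} if it and its first two covariant derivatives are bounded by $e^{C\ell}$.

We use the following theorem of G.~Chen \cite[Theorem 1.11]{Ch}.

\begin{theorem}\label{chen}
Let $\omega',\chi'$ be K\"ahler forms on a compact $p$-dimensional manifold, with maximal slope less than $a$. Let $f>-a^{1-p}/(2p)$ be smooth, with $\int f\omega'^p=\int(a\chi'^p-p\,\omega'\wedge\chi'^{p-1})$. Then there is a K\"ahler form $\chi\in[\chi']$ with $a\chi^p-p\,\omega'\wedge\chi^{p-1}=f\omega'^p$ and $P(\chi)<a$, where $P$ is computed using $\omega'$.
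\end{theorem}

Taking $f$ to be a positive constant, we see that $M$ carries a smooth $(s+\ep)$-subsolution for every $\ep>0$. The problem is to control its oscillation.

Let $Z\subseteq M$ be irreducible of dimension $p\ge1$, and let $\pi:N\to Z$ be a resolution obtained by blowing up smooth centres. We omit $\pi^*$ from the notation. There are a K\"ahler form $\kappa$ on $N$ and a function $\rho\le0$, with logarithmic poles along the exceptional divisor, such that $\chi_\rho=\kappa$ off that divisor. For small $\ep>0$ put
$$\omega_\ep=\omega+\ep^2\kappa,\qquad\chi^\ep_v=\chi_v+\ep\kappa,\qquad s_\ep=s+(p+2)\ep,$$
and define $Q_\ep,P_\ep$ using $\omega_\ep$. Then
\begin{equation}\label{pert}
Q_\ep(\chi+\ep\kappa)\le Q(\chi)+p\ep,\qquad P_\ep(\chi+\ep\kappa)\le P(\chi)+p\ep.
\end{equation}
Pulling back an $(s+\ep)$-subsolution gives $\underline v\in C^\infty(N)$ with $Q_\ep(\chi^\ep_{\underline v})\le s_\ep-\ep$. So Theorem \ref{chen} applies to $\omega_\ep$, $\chi_0^\ep$ and $a=s_\ep$. Set
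$$\MM(v)=s_\ep(\chi^\ep_v)^p-p\,\omega_\ep\wedge(\chi_v^\ep)^{p-1},\qquad m_\ep=\int_N\MM(v).$$
The number $m_\ep$ does not depend on $v$, and $\ep/C\le m_\ep\le C$.

For smooth $Z$, results of the following kind appear in \cite{Ch,FM,L2}. We give a proof that covers singular $Z$. Its first step adapts a Cauchy--Schwarz argument of Popovici \cite{Po}. The remaining steps are Demailly's regularization \cite{De}, which Liu \cite{L2} showed to preserve bounds on $P$ and $Q$.

\begin{theorem}\label{sing}
There are a proper analytic subset $Z_*\subset Z$ containing $Z_{\rm sing}$, a constant $\eta>0$ and an $x_{Z_*}$-moderate function $\psi_Z$ on $Z\setminus Z_*$ with
$$-Cx_{Z_*}\le\psi_Z\le0,\qquad\chi_{\psi_Z}>0,\qquad P(\chi_{\psi_Z})\le s-\eta.$$
If $\mu(Z)<s$, the same holds with $Q$ in place of $P$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $g>0$ be smooth with $\int_Ng\kappa^p=1$. Put $b=s_\ep^{1-p}/(4p)$ and $a=m_\ep+b\int\omega_\ep^p$, so that $a$ is bounded away from zero as $\ep\to0$. Theorem \ref{chen} gives $\chi=\chi^\ep_v$ with $\MM(v)=ag\kappa^p-b\omega_\ep^p$ and $P_\ep(\chi)<s_\ep$. In terms of the eigenvalues of $\omega_\ep$,
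$$s_\ep-P_\ep(\chi)=\nu_p-b\,\nu_1\cdots\nu_p+ag\frac{\kappa^p}{\chi^p}\ge ag\frac{\kappa^p}{\chi^p}.$$
By Cauchy--Schwarz,
$$\int_N(s_\ep-P_\ep(\chi))\,g\kappa^p\ge\frac{a}{\int_N\chi^p}\ge4\eta,$$
with $\eta>0$ independent of $g$ and $\ep$.

Consider the convex set of $h\in L^2$ such that $h\ge P_\ep(\chi)$ for some K\"ahler $\chi\in[\chi_0^\ep]$ with $P_\ep(\chi)\le s_\ep$. Its closure contains the constant $s_\ep-4\eta$. Otherwise the Hahn--Banach theorem would give a strictly separating probability density $g\in L^2$. Since $0\le P_\ep\le s_\ep$, we could take $g$ smooth and positive, contradicting the last inequality.

Letting $\ep\to0$, we obtain K\"ahler forms $\chi_k$ converging weakly to a positive current $\chi_0+dd^cu$, with $(P(\chi_k)-s+4\eta)_+\to0$ in $L^2$. If $\mu(Z)<s$, then $m_\ep$ is itself bounded away from zero, and this step and the following ones work with $b=0$ and $Q$ in place of $P$.

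\emph{Step 2.} Fix a small $\ep$ and put $a'=s-4\eta+p\ep$. Cover $N$ by finitely many coordinate balls $U_i$. Take them so small that near $\overline U_i$ there is a form $\omega_i>0$ with constant coefficients and $\omega\le\omega_i\le\omega_\ep$. Write $\chi_0^\ep=dd^ch_i$ there. By (\ref{pert}) and Jensen's inequality, the mollifications of $h_i+u$ are uniformly strictly plurisubharmonic, and their Hessians satisfy $P\le a'$ with respect to $\omega_i$.

Let $\mathcal K_i$ be the Bergman kernel of $U_i$ for the weight $e^{-m(h_i+u)}$, restricted to the diagonal. We claim that where $\mathcal K_i>0$, the form $\frac1mdd^c\log\mathcal K_i$ is positive and satisfies the same bound.

First take a smooth strictly plurisubharmonic weight $\varphi$, with kernel $\mathcal K$. Fix $z$, let $k=\mathcal K(\cdot,z)/\mathcal K(z,z)^{1/2}$, and let $l$ be an affine function vanishing at $z$. Then $\bar lk$ is orthogonal to the holomorphic functions, and
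$$|dl|^2_{\partial\bar\partial\log\mathcal K}(z)\le\int|lk|^2e^{-\varphi}\le\int|dl|^2_{\partial\bar\partial\varphi}\,|k|^2e^{-\varphi}.$$
The first inequality is the extremal property of the Bergman metric, tested on $lk$. The second is H\"ormander's estimate for $\bar lk$. Thus the inverse Hessian of $\log\mathcal K$ is at most an average of inverse Hessians of $\varphi$. Apply this to the mollifications of $m(h_i+u)$. Their kernels decrease to $\mathcal K_i$, and converge locally smoothly by Montel's theorem. The claim follows.

\emph{Step 3.} Put $w_i=\frac1m\log\mathcal K_i-h_i$, and choose $U_i'\Subset U_i''\Subset U_i$ with the $U_i'$ covering $N$. On $U_i''\cap U_j''$ we have $w_i\le w_j+C/m$, with $C$ independent of $m$. Indeed, $h_i-h_j$ is pluriharmonic, so on a ball of fixed size about a point $z$ the two weighted norms are identified by a holomorphic factor. One cuts off an extremal function for $\mathcal K_i(z)$ and corrects it on $U_j$ by H\"ormander's theorem, with the extra weight $2p\log|\cdot-z|+|\cdot|^2$. In particular, the zero sets of the $\mathcal K_i$ form a proper analytic subset of $N$.

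Take $\theta_i\le0$, equal to $0$ on $U_i'$ and to $-1$ near $\partial U_i''$. Let $w$ be the regularized maximum, of width $1/m$, of the functions $w_i+(C+3)\theta_i/m$ on $U_i''$. For large $m$ we get $P(\chi_w+2\ep\kappa)\le a'$. Then $\psi_Z=(w+2\ep\rho)/(1+2\ep)-C$ satisfies $P(\chi_{\psi_Z})\le(1+2\ep)a'\le s-\eta$. Let $Z_*$ be the image of the zero set together with the exceptional divisor. The growth bounds follow from the \L ojasiewicz inequality for the real analytic functions $\mathcal K_i$ and for the Jacobian minors of $\pi$.
\end{proof}

If $Z$ is a point, we set $Z_*=\emptyset$ and $\psi_Z=0$. The next lemma extends subsolutions off a subvariety.

\begin{lemma}\label{ext}
Let $W\subset Y$ be analytic sets with $Y\setminus W$ smooth of pure dimension. Let $v$ be an $\ell$-moderate $a$-subsolution, $a\le s+1$, on an open subset of $Y\setminus W$. Here either $\ell=x_W$, or $\ell=R$ and $x_W\le5R$ on that subset. Given $C_0$, there is $K$, independent of $R$, such that the following holds. On the part of $\{x_Y>K\ell\}$ lying over that subset, the nearest point projection ${\rm pr}$ to $Y$ is smooth, and there is a smooth $(a+e^{-C_0\ell})$-subsolution differing from $v\circ{\rm pr}$ by at most $e^{-C_0\ell}$.
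\end{lemma}

\begin{proof}
Apply the \L ojasiewicz inequality to the Jacobian minors of local generators of the ideal of $Y$. By the implicit function theorem, in a ball of radius $e^{-C\ell}$ about a point of the given subset, $Y$ is a holomorphic graph with bounded gradient. By Cauchy's estimates, ${\rm pr}$ and $d(\cdot,Y)^2$ are smooth on a smaller ball of this type, with three derivatives bounded by $e^{C\ell}$.

Put $\tilde v=v\circ{\rm pr}+e^{K_1\ell}d(\cdot,Y)^2$. Along $Y$, the tangential block of $\chi_{\tilde v}$ is $\chi_v\ge\omega/a$, the mixed block is $O(e^{C\ell})$, and the normal block is at least $(e^{K_1\ell}/C-e^{C\ell})\omega$. So $Q(\chi_{\tilde v})\le a+\frac12e^{-C_0\ell}$ there if $K_1$ is large. Moving from ${\rm pr}(q)$ to $q$ changes $\chi_{\tilde v}$ by at most $e^{C'\ell}d(q,Y)$. No third derivatives of $v$ occur here, since its derivatives are evaluated at ${\rm pr}(q)$ in both cases. Now take $K$ large.
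\end{proof}

For large $K$, the projection changes $x_W$ by at most $1$, and likewise $x_{W'}$ for a given $W'\subset W$.

Finally we recall a Chern--Levine--Nirenberg inequality on $N$. Let $\xi\ge1$ satisfy $dd^c\xi\le C\kappa$ as currents. Let $u\le0$ be smooth, with $C_0\kappa+dd^cu\ge0$ on $N$ and $u\ge-b$ on an open set $U$. Let $T$ be a smooth closed positive $(1,1)$-form and $k=p-1$, or let $T=1$ and $k=p$. Then
\begin{equation}\label{cln}
\int_U\xi\,T\wedge(C_0\kappa+dd^cu)^k\le C(1+b)\int_N\xi\,T\wedge\kappa^k .
\end{equation}
To see this, replace $u$ by a regularized maximum of $u$ and $-b-1$, add a constant to make it nonnegative, and move $dd^c$ onto $\xi$ one factor at a time.

\section{Zero and second order estimates}

In this section $Z$ is irreducible of dimension $p\ge1$, and $W'\subset W$ are analytic subsets of $M$ of dimension less than $p$. We assume that $Z_*\subset W$ and that \emph{every component of $W'$ has slope $s$}. Write $x=x_W$ and $y=x_{W'}$, chosen so that $y\le x$.

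Choose the resolution $N$ to be an isomorphism over $Z\setminus W$, with $\pi^{-1}(W')=E_2$ and $\pi^{-1}(W)=E_1\cup E_2$. Here $E_1+E_2$ is a reduced normal crossing divisor, and either part may be empty. Let $\xi_i\ge1$ be a positive multiple of $-\log|\sigma_i|^2$, where $\sigma_i$ is a defining section of $E_i$, and put $\xi=\xi_1+\xi_2$. We may arrange that $y\le\xi_2\le Cy$ and $x\le\xi\le Cx$.

For a small fixed $\tau>0$ put $\psi=(1-\tau)\psi_Z+\tau\rho-\tau^2(\xi+\log\xi)$. This function is $x$-moderate on $Z\setminus W$, it satisfies $\psi\asymp-x$, and
$$\chi_\psi\ge(1-\tau)\chi_{\psi_Z}+\tfrac\tau2\kappa+\tau^2\xi^{-2}d\xi\wedge d^c\xi.$$
Since $|d\xi|_\kappa/\xi\to\infty$ as $\xi\to\infty$, the last term forces $Q-P=\nu_p$ to tend to zero there. So, after decreasing $\eta$, we have $\chi_\psi=\eta\kappa+\Theta$ with
\begin{equation}\label{psi}
\Theta>0,\quad P(\Theta)\le s-\eta,\quad Q(\Theta)\le C,\quad\text{and}\quad Q(\Theta)\le s-\eta\ \text{ on }\{x\ge R_0\},
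\end{equation}
for some fixed $R_0$.

\begin{theorem}\label{key}
Suppose that there is $R_1$ such that, for every $A>0$, the set $Z\cap\{R_1<x<\infty\}$ carries an $s$-subsolution $F_A$ with
$$-C_A\log y\le F_A\le-A\log y+C_A.$$
Fix $A>0$. Then for all large $R$ there are $R$-moderate $(s+C/R)$-subsolutions $v_R$ on $Z\cap\{x<5R\}$ with
$$-C\log y\le v_R\le C,\qquad|v_{2R}-v_R|\le C,$$
and $v_R\le-A\log y+C$ where $x\ge R/2$.
\end{theorem}

The proof occupies the rest of this section. Let $\beta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. For $2\le S\le R$ put $S'=R/\sqrt S$ and
$$\zeta_S=\begin{cases}\beta(\xi_2/S)\,\beta(\xi_1/S'),&S\le R^{2/3},\\ \beta(\xi_2/S),&S>R^{2/3}.\end{cases}$$
The obstacle is $\Gamma=\Gamma_R=-3A\sum_S\zeta_S$. It is smooth on $N$, is supported in $\{\xi\ge R^{2/3}/2\}$, and satisfies
\begin{equation}\label{obst}
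\begin{gathered}
-C\log y\le\Gamma\le0,\qquad\|\Gamma\|_{C^2}\le e^{CR},\qquad|\Gamma_{2R}-\Gamma_R|\le C,\\
\Gamma\le-A\log y+C\quad\text{on }\{R/2\le x\le5R\}.
\end{gathered}
\end{equation}
For the third bound, note that at a given point only boundedly many $\zeta_S$ change when $R$ is doubled. For the fourth, there are two cases. If $\xi_1\ge R/4$, then $\zeta_S=1$ for $16\le S\le\min(\xi_2,R)$. If $\xi_2\ge R/4$, then $\zeta_S=1$ for $R^{2/3}<S\le R/4$.

Put $\ep=1/R$ and $dV=\kappa^p/\int\kappa^p$. We consider the equation
\begin{equation}\label{pde}
\MM(v)=m_\ep\,e^{R(v-\Gamma)}dV,\qquad\chi:=\chi_v^\ep>0 .
\end{equation}
The next two lemmas also hold with $\Gamma$ replaced by $0$. The computation in the first follows \cite{W,SW,Ch}.

\begin{lemma}\label{c2}
Equation (\ref{pde}) has a smooth solution. It satisfies $v\le\Gamma+C$ and
$$\log\Lambda_\kappa\chi\le CR+A_0\big(v-\psi+\sup(\psi-v)\big),$$
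where $A_0>0$ is independent of $R$.
\end{lemma}

\begin{proof}
We prove the estimates first. At a maximum of $v-\Gamma$ we have $\chi\le e^{CR}\kappa$, so $m_\ep e^{R(v-\Gamma)}\le e^{CR}$. Hence $v\le\Gamma+C$.

Put $\Lambda=\Lambda_\kappa\chi$ and $G=\MM(v)/\chi^p>0$, so that $Q_\ep(\chi)+G=s_\ep$. In particular $\chi\ge\ep^2\kappa/C$. Take normal coordinates for $\kappa$ in which the matrix $X$ of $\chi$ is diagonal, and let $g$ be the matrix of $\omega_\ep$. Set
$$H=X^{-1}gX^{-1}+GX^{-1},\qquad\lt f=\tr\big(H(f_{i\bar j})\big).$$
With subscripts denoting derivatives,
\begin{align*}
(\tr X^{-1}g)_{k\bar k}={}&\tr\big(X^{-1}gX^{-1}(-X_{k\bar k}+X_kX^{-1}X_k^*+X_k^*X^{-1}X_k)\big)\\
&-2\,{\rm Re}\tr(X^{-1}X_kX^{-1}g_{\bar k})+\tr(X^{-1}g_{k\bar k}).
\end{align*}
The term containing $X_k^*X^{-1}X_k$ absorbs the cross term, with an error $\tr(g^{-1}g_{\bar k}X^{-1}g_k)\le C\ep^{-4}$. Using also $G_{k\bar k}\ge G(\log G)_{k\bar k}$, we obtain from the equation
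$$\sum_k\tr(HX_{k\bar k})\ge\sum_k\tr(HX_kX^{-1}X_k^*)+GR\,\triangle_\kappa(v-\Gamma)-C\ep^{-4}.$$
Since $\chi$ is closed, the left side is at most $\lt\Lambda+C\Lambda\tr H$, and $\partial\Lambda=\sum_kX_ke_k$, where the $e_k$ are the coordinate vectors. By Cauchy--Schwarz, $|\partial\Lambda|_H^2\le\Lambda\sum_k\tr(HX_kX^{-1}X_k^*)$. If $\Lambda\ge e^{C_1R}$ with $C_1$ large, then $\triangle_\kappa(v-\Gamma)\ge0$, and so
$$\lt\log\Lambda\ge-C\tr H-1.$$

Next diagonalize $\chi$ in a unitary frame for $\omega_\ep$, with entries $1/\nu_i$. Let $b_i$ be the diagonal entries of $\Theta+\ep\kappa$. By (\ref{pert}) and (\ref{psi}), $\sum_{i<p}1/b_i\le s_\ep-\eta$. Since $\nu_i^2b_i\ge2\nu_i-1/b_i$,
$$\lt(\psi-v)\ge\eta\tr H+\sum_{i<p}\nu_i^2b_i-s_\ep-(p-1)G\ge\eta\tr H+\eta-2\nu_p-(p+1)G.$$
Now $\nu_p\le C/\Lambda$ and $G\le e^{CR}/\Lambda$. So the right side is at least $\eta\tr H+\eta/2$ when $\Lambda\ge e^{C_1R}$. For large $A_0$ it follows that $\Lambda\le e^{C_1R}$ at a maximum of $\log\Lambda+A_0(\psi-v)$. This gives the second estimate.

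For existence, fix $R$ and solve $\MM(v)=e^{Rv+f}dV$ by the continuity method, starting from the $f$ for which $\underline v$ is a solution. The linearization is invertible because $R>0$. The maximum principle applied to $v-\underline v$ bounds $v$. The computation above, with $\underline v$ in place of $\psi$ and constants depending on $R$, bounds $\Lambda$. The operator $Q_\ep+G$ is convex in $\chi$, so the complex Evans--Krylov estimate \cite{TWWY} and Schauder theory give the higher derivatives.
\end{proof}

Fix $R_2>\max(R_0,R_1)$ and write $\bar v=\sup v$. By Lemma \ref{c2}, $\bar v\le C$.

\begin{lemma}\label{c0}
{\rm(a)} $v\ge\bar v+\psi-C$.

{\rm(b)} Let $F$ be an $s$-subsolution on a neighbourhood in $Z\setminus W$ of $\{R_2\le x<\infty\}$. If $F\le\Gamma$ on this set and $F\le v$ on $\{x=R_2\}$, then $F\le v+C$ on this set.

{\rm(c)} $v\ge\bar v-C\log y$.
\end{lemma}

\begin{proof}
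(a) We use an auxiliary Monge--Amp\`ere equation, in the spirit of \cite{GPT}. By \cite{Y}, solve
$$(\eta\kappa+dd^ch)^p=b\,(1+\bar v-v)\kappa^p,\qquad\sup h=0,$$
where $b$ is a constant. Since $dd^cv\ge-C\kappa$, the function $\bar v-v$ is bounded in $L^2$. Hence $b\asymp1$, and $h\ge-C$ by \cite{Ko}. It suffices to show that $\psi+h-v\le C-\bar v$ at a maximum point of the left side.

If $v\ge\Gamma$ at that point, this follows from $\psi-\Gamma\le C$ and $\bar v\le C$. Otherwise $\MM(v)\le C\kappa^p$ there. At the maximum we have $\chi\ge(\Theta+\ep\kappa)+(\eta\kappa+dd^ch)$, so
$$\eta\le s_\ep-P_\ep(\chi)=\nu_p+G\le C(\kappa^p/\chi^p)^{1/p}+C\kappa^p/\chi^p.$$
Thus $(\eta\kappa+dd^ch)^p\le\chi^p\le C\kappa^p$, and $\bar v-v\le C$ at that point, as required.

(b) For sufficiently small $\tau>0$, $F-\tau x$ is an $(s+\ep)$-subsolution, and $F-\tau x-v$ attains its maximum. If it does so where $x>R_2$, then $\chi\ge\ep\kappa$ and $Q_\ep(\chi)\le s_\ep-\ep$ there. So $\MM(v)\ge\ep^{p+1}\kappa^p$, and (\ref{pde}) gives $v\ge\Gamma-C\ge F-C$ at that point. Let $\tau\to0$.

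(c) On $\{x\le R_2\}$ use (a). Elsewhere apply (b) to $F_{A'}+\bar v-C$, where $A'$ is chosen so that $\Gamma\ge-A'\log y$.
\end{proof}

The next lemma shows that the obstacle does not pull the whole solution down. It is here that the slopes of the components of $W'$ are used.

\begin{lemma}\label{energy}
$\bar v\ge-C$.
\end{lemma}

\begin{proof}
Let $w$ solve (\ref{pde}) with $\Gamma$ replaced by $0$, and put $\chi_\tau=\chi^\ep_{\tau v+(1-\tau)w}$. Then
$$\MM(v)-\MM(w)=dd^c(v-w)\wedge\Omega,\qquad\Omega=p\int_0^1\big(s_\ep\chi_\tau^{p-1}-(p-1)\omega_\ep\wedge\chi_\tau^{p-2}\big)d\tau.$$
The form $\Omega$ is closed, and it is positive because $Q_\ep(\chi_\tau)<s_\ep$. Write $\|f\|^2=\int df\wedge d^cf\wedge\Omega$. We claim that
\begin{equation}\label{en}
\|\Gamma\|^2\le C/R.
\end{equation}

Put $u=v-\bar v+w-\sup w$. Then $\Omega\le C(C_0\kappa+dd^cu)^{p-1}$, and $-C\log y\le u\le0$ by Lemma \ref{c0}(c). By (\ref{cln}), for $j=1,2$, all $S\ge2$ and every smooth closed positive $(1,1)$-form $T$,
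\begin{equation}\label{cln2}
\int_{\{\xi_2\le S\}}\xi_j\,T\wedge\Omega\le C\log S\int_N\xi_j\,T\wedge\kappa^{p-1}.
\end{equation}
Taking $j=2$ and summing over dyadic shells gives
\begin{equation}\label{cln3}
\int_{\{\xi_2\ge S/2\}}T\wedge\Omega\le C\,\frac{\log S}S\int_N\xi_2\,T\wedge\kappa^{p-1}.
\end{equation}

Let $\gamma$ be smooth and convex on $[0,\infty)$, with $\gamma(0)=0$, with $\gamma''=1$ on $[0,1]$, and constant on $[2,\infty)$. For $r\ge1$ the form
$$T_{i,r}=C\kappa+dd^c\big(r\gamma(\xi_i/r)\big)$$
is smooth, closed and positive. It dominates $r^{-1}d\xi_i\wedge d^c\xi_i$ on $\{\xi_i\le r\}$. For $j\ne i$ we have $\int\xi_jT_{i,r}\wedge\kappa^{p-1}\le C$, uniformly in $r$. To see this, integrate by parts and use the Poincar\'e--Lelong formula, noting that $|r\gamma(\xi_i/r)|\le C\xi_i$ and that $\xi_i$ is integrable on both $N$ and $E_j$.

Apply (\ref{cln3}) to $T_{1,S'}$, and (\ref{cln2}) with $j=1$ to $T_{2,S}$. We get
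\begin{align*}
\int_{\{\xi_1\le S',\ \xi_2\ge S/2\}}d\xi_1\wedge d^c\xi_1\wedge\Omega&\le C\,\frac{S'}{S}\log S,\\
\int_{\{\xi_2\le S,\ \xi_1\ge S'/2\}}d\xi_2\wedge d^c\xi_2\wedge\Omega&\le C\,\frac{S}{S'}\log S.
\end{align*}
Hence $\|\zeta_S\|^2\le C\log S/(SS')$ for $S\le R^{2/3}$.

For larger $S$, let $\theta$ be the smooth form equal to $dd^c\xi_2$ off $E_2$. Its class is a multiple of $[E_2]$. Each component $E$ of $E_2$ maps either onto a component of $W'$ of dimension $p-1$, which has slope $s$, or onto a set of smaller dimension. In both cases
$$\int_E\big(s\chi_0^{p-1}-(p-1)\omega\wedge\chi_0^{p-2}\big)=0.$$
(If $p=1$, then $W'$ and $E_2$ are empty.) Therefore $\int\theta\wedge\Omega=O(\ep)$. Since $\int dd^c(S\gamma(\xi_2/S))\wedge\Omega=0$,
\begin{align*}
\frac1S\int_{\{\xi_2\le S\}}d\xi_2\wedge d^c\xi_2\wedge\Omega&\le-\int\gamma'(\xi_2/S)\,\theta\wedge\Omega\\
&\le C\ep+C\int\min(\xi_2/S,1)\,\kappa\wedge\Omega\ \le\ C\,\frac{\log S}S.
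\end{align*}
Here we subtracted $\gamma'(0)$ from $\gamma'$, and then used (\ref{cln2}) and (\ref{cln3}) with $T=\kappa$, together with $\ep\le1/S$. Hence $\|\zeta_S\|^2\le C\log S/S^2$ for $S>R^{2/3}$.

In both ranges, $\|\zeta_S\|\le CR^{-1/2}S^{-1/4}\sqrt{\log S}$. Summing over the powers of two $S$ proves (\ref{en}).

Now let $\sigma_v=e^{R(v-\Gamma)}dV$ and $\sigma_w=e^{Rw}dV$. These are probability measures. Integration by parts gives
$$m_\ep\int(v-w-\Gamma)(\sigma_v-\sigma_w)\le-\|v-w\|^2+\|\Gamma\|\,\|v-w\|\le\tfrac14\|\Gamma\|^2.$$
Since $m_\ep\ge1/(CR)$, it follows that
$$\int(v-\Gamma)\sigma_v-\int w\,\sigma_v\le C+\bar v-\int w\,\sigma_w-\int\Gamma\sigma_w .$$
The left side is at least $-C$, by Jensen's inequality and $w\le C$. On the right, $-we^{Rw}\le1/R$. Evaluating the equation for $w$ at its maximum gives $\sigma_w\le CR\,dV$. Also $|\Gamma|\le C\log R$, and the support of $\Gamma$ has volume at most $C\exp(-R^{2/3}/C)$. So the right side is at most $C+\bar v$.
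\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The three lemmas give
$$-C\log y\le v\le\Gamma+C,\qquad\psi-v\le C,\qquad\Lambda_\kappa\chi\le e^{C(R+x)}.$$
Put $K=(p+2)/\eta$ and $v_R'=(1-K\ep)v+K\ep\psi$. Then $\chi_{v'_R}\ge(1-K\ep)\chi+K\ep\Theta$. By (\ref{psi}), $v_R'$ is an $(s+C/R)$-subsolution on $Z\setminus W$, and an $s$-subsolution on $\{x\ge R_0\}$. Also $v_R'\le v+C$ everywhere, and $v_R'=v+O(1)$ on $\{x\le10R\}$.

Since $|\Gamma_{2R}-\Gamma_R|\le C$, we may apply Lemma \ref{c0}(b) for the parameter $2R$ to $v_R'-C$, and for the parameter $R$ to $v_{2R}'-C$. This gives $|v'_{2R}-v'_R|\le C$ on $\{x\le5R\}$. By (\ref{obst}), $v_R'$ now has every required property except the bound on its derivatives.

On $\{x<7R\}$ we have $\ep^2\kappa/C\le\chi_{v_R'}\le e^{CR}\kappa$. Interior estimates for the Laplacian bound the $C^{1,1/2}$ norm of $v_R'$ on $\{x<6R\}$ by $e^{CR}$. Mollify at scale $e^{-K_1R}$ in a fixed finite atlas of $N$, and patch with a fixed partition of unity. Call the result $v_R$. It is $R$-moderate on $\{x<5R\}$, and $|v_R-v_R'|\le1$. The form $\chi_{v_R}$ differs from an average of nearby values of $\chi_{v_R'}$ by $O(e^{(C-K_1/2)R})$. For large $K_1$, convexity of $Q$ gives $Q(\chi_{v_R})\le s+C/R$.
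\end{proof}

\section{Proof of the Main Theorem}

Call an analytic set $Y\subseteq M$ \emph{tame} if for all large $R$ there are bounded $(s+C/R)$-subsolutions $u_R$ on the open sets $\{x_Y>R\}\subseteq M$, with $|u_{2R}-u_R|\le C$ on $\{x_Y>2R\}$. A shift of the index shows that this does not depend on the choice of $x_Y$.

\begin{theorem}\label{tame}
Every analytic subset of $M$ is tame. For $Y=M$, the functions $u_R$ can be chosen so that
$$-C\log\min(x_\Sigma,R)\le u_R\le C,$$
where $\Sigma$ is a finite union of proper subvarieties of slope $s$.
\end{theorem}

We first show how to combine the members of a tame family into one $s$-subsolution. Let $W$ be tame, with family $u_R$, and write $x=x_W$. For the finitely many small $R$, including $R=1$, set $u_R=0$. Given a large constant $B$, define for finite $r$ with $2\le r\le x$
$$\Phi_r=u_R-B\log R,\qquad\text{where }R<r\le2R.$$
Then $\Phi_2=0$, and for $r\le r'$,
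\begin{equation}\label{Phi}
\tfrac B2\log(r'/r)-2B\le\Phi_r-\Phi_{r'}\le2B\log(r'/r)+2B.
\end{equation}
We will allow $r$ to depend on the point.

\begin{lemma}\label{glue}
Given $\eta>0$, there is $R_1$ with the following property. Let $U\subset M$ be open, and let $\ell$ be finite and continuous on $U$, with $R_1\le\ell\le x$. Suppose that $U$ carries an $(s-\eta)$-subsolution $\psi\asymp-\ell$. Then, for every large $B$, it carries an $s$-subsolution equal to $\Phi_\ell+O(1)$.
\end{lemma}

\begin{proof}
Take $K$ large in terms of $\eta$ and the family $u_R$, and then take $R_1\gg K$. For $R\ge R_1/4$ the function
$$f_R=\Big(1-\frac KR\Big)u_R+\frac KR\psi-B\log R$$
is an $s$-subsolution on $\{\ell>R\}$. The first of these is defined on all of $U$. Since $|u_R|\le C\log R$, we have $f_R=u_R-B\log R+K\psi/R+O(1)$, with an error independent of $B$. So for large $B$, each $f_R$ after the first is smaller than $f_{R/2}$ on $\{R<\ell\le2R\}$. Hence $F=\max_{R<\ell}f_R$ is locally the maximum of a fixed finite collection, and is an $s$-subsolution.

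The largest admissible $R$ gives $F\ge\Phi_\ell-C$. By (\ref{Phi}), every $f_R$ is at most $\Phi_\ell+C+2B\log(\ell/R)-\ell/(CR)$, and this is at most $\Phi_\ell+C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
We use induction on $p=\dim Y$. Near a point, a large multiple of $|z|^2$ is an $s$-subsolution, so finite sets are tame. Let $p\ge1$, and let $Z$ range over the $p$-dimensional components of $Y$. Let $W$ be the union of $Y_{\rm sing}$, the sets $Z_*$ and the components of smaller dimension. By induction $W$ is tame. Define $\Phi_r$ from its family $u_R$.

\emph{Step 1: removing the components of slope less than $s$.} Put $W_0=W$. If $W_{j-1}$ has a component $V_j$ with $\mu(V_j)<s$, let $W_j$ be the union of $(V_j)_*$ and the other components. This decreasing chain stops at a set $W'=W_m$ all of whose components have slope $s$. Define
$$y=y_m=x_{W'},\qquad y_{j-1}=y_j+x_{V_j},\qquad x=y_0.$$
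Each $y_j$ is an admissible choice of $x_{W_j}$.

By Theorem \ref{sing}, for small $\tau$ the function $\psi_{V_j}-\tau y_j$ is a $y_j$-moderate $(s-2\eta)$-subsolution on $W_{j-1}\setminus W_j$, for some $\eta>0$. It is comparable to $-y_j$. Extend it by Lemma \ref{ext} to $U_j=\{y_{j-1}>Ky_j\}$, with $K$ large. Lemma \ref{glue}, with $\ell=y_j+R_1$, gives an $s$-subsolution $F_j=\Phi_{y_j}+O(1)$ on $U_j$.

Suppose now that $a\ge s$ and that $G$ is an $a$-subsolution on an open set $U$, with
$$G=\Phi_{\min(y_{j-1},R)}+O(1).$$
We allow $R=\infty$ if $U\cap W=\emptyset$. Near any point of $U\setminus U_j$ we have $\min(y_{j-1},R)\le2Ky_j$. So by (\ref{Phi}), $F_j-C<G$ near $U\cap\partial U_j$ for a large $C$ independent of $R$. Replace $G$ by $\max(G,F_j-C)$ on $U\cap U_j$. The result is an $a$-subsolution on $U$, equal to $\Phi_{\min(y_j,R)}+O(1)$.

Carry this out for $j=1,\dots,m$, starting from $u_R-B\log R$. We obtain $(s+C/R)$-subsolutions
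$$\hat u_R=\Phi_{\min(y,R)}+O(1)\quad\text{on }\{x>R\}.$$

\emph{Step 2: the components of dimension $p$.} Each $Z$, together with $W$ and $W'$, is in the setting of section 3. Extend the functions $\psi$ of (\ref{psi}) by Lemma \ref{ext} to $U_0=\{x>R_1,\ x_Y>Kx\}$, increasing $R_1$ and $K$ if necessary. Lemma \ref{glue} gives an $s$-subsolution on $U_0$ equal to $\Phi_x+O(1)$. The procedure of Step 1, with $R=\infty$, turns it into an $s$-subsolution
$$F=\Phi_y+O(1)\quad\text{on }U_0.$$
Since $B$ can be arbitrarily large, (\ref{Phi}) shows that the restrictions $F|_Z$ satisfy the hypothesis of Theorem \ref{key}.

Now fix $B$ and apply that theorem to each $Z$ with $A=2B$. Extend the resulting functions by Lemma \ref{ext}, keeping the name $v_R$. They are $(s+C/R)$-subsolutions on $\{x_Y>K'R,\ x<4R\}$ for some $K'\ge4K$, and
\begin{equation}\label{vR}
-C\log y\le v_R\le C,\qquad|v_{2R}-v_R|\le C,\qquad v_R\le\Phi_y+C\ \text{ where }x\ge R.
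\end{equation}

\emph{Step 3: gluing.} We work on $\{x_Y>K'R\}$. Where $x<4R$, put $g_R=\max(v_R,F-C_1)$, omitting the second entry when $x\le R_1$. For large $C_1$ the first entry dominates near $x=R_1$, so $g_R$ is an $(s+C/R)$-subsolution. By (\ref{vR}), $|g_R-\hat u_R|\le C_2$ on $\{R<x<4R\}$. Define
$$u_R^Y=\max\Big(g_R-\frac{2C_2}Rx,\ \hat u_R-4C_2\Big),$$
using each entry where it is defined. The first dominates near $x=R$ and the second near $x=4R$. So $u_R^Y$ is an $(s+C/R)$-subsolution on all of $\{x_Y>K'R\}$, and
$$u_R^Y=\max\big(v_R,\Phi_{\min(y,R)}\big)+O(1),$$
where $v_R$ is omitted when $x\ge4R$. By (\ref{Phi}) and (\ref{vR}),
$$|u^Y_{2R}-u_R^Y|\le C,\qquad-C\log\min(y,R)\le u_R^Y\le C.$$
Thus $Y$ is tame. When $Y=M$ no extension is needed in Step 2, and we take $\Sigma=W'$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $u_R$ be the family for $Y=M$. The maximum principle gives
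$$\phi_t\ge u_R-\sup u_R+\Big(c-\frac{s+C/R}n\Big)t.$$
Choosing $R\asymp2+t$ yields (\ref{main}) and the first inequality in (\ref{main2}).

For the second, let $\bar\phi$ be the average of the flow over $[0,t]$. By convexity, $Q(\chi_{\bar\phi})\le nc-n\min\phi_t/t$. Restricting to a subvariety and integrating shows that every slope is at most this constant. Hence $s\le nc-n\min\phi_t/t$.
\end{proof}

\section{Proof of the Corollary}

By (\ref{main2}), (ii) implies (i). Suppose that (iii) holds. Writing $J_\omega$ for $J$, we have $J_{\omega+\ep\chi_0}\ge\ep J_{\chi_0}-C$ for each $\ep>0$. By \cite[Theorem 1.1]{Ch}, this coercivity implies that no subvariety has larger slope than $M$ with respect to $\omega+\ep\chi_0$. Letting $\ep\to0$ gives (i).

From now on assume (i), and put $y=x_\Sigma$. By (\ref{main}), $\phi_t\ge-C\log y$.

\medskip\noindent\emph{The upper bound.} Put $b=\sup\phi_t$ and $\lambda_t=\sum_{k=0}^n\chi_{\phi_t}^k\wedge\chi_0^{n-k}$. The functional
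$$I(\phi)=\frac1{(n+1)!}\sum_{k=0}^n\int_M\phi\,\chi_\phi^k\wedge\chi_0^{n-k}$$
is constant along the flow, so $\int\phi_t\lambda_t=0$ and $b\ge0$. Applying (\ref{cln}) on dyadic shells gives
\begin{equation}\label{tail}
\lambda_t(\{y\ge S\})\le C(b+\log S)/S.
\end{equation}
The total mass of $\lambda_t$ is fixed, so the right side may be replaced by a multiple of its square root. Summing over $S$, we find $\int\log y\,\lambda_t\le C\sqrt{1+b}$. By Green's formula,
$$b\le C+C\int(\phi_t+C\log y)\chi_0^n\le C+C\int(\phi_t+C\log y)\lambda_t\le C\sqrt{1+b}.$$
Hence $b\le C$. Together with (\ref{main2}), this proves (ii).

\medskip\noindent\emph{The time derivative.} We use a differential inequality that also appears in \cite{L2}, where $\dot\phi\to0$ uniformly is proved. Let $\lt$ now be the linearization of the right side of (\ref{flow}). The maximum principle for $\dot\phi$ bounds $Q=Q(\chi_{\phi_t})$. By Cauchy--Schwarz,
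$$(\partial_t-\lt)\ddot\phi=-\tfrac2n\tr(\chi^{-1}\dot\chi\chi^{-1}\dot\chi\chi^{-1}\omega)\le-\frac{2n}{Q}\,\ddot\phi^{\,2}.$$
Hence $\ddot\phi\le C/t$. Taylor's formula and (ii) give $|\dot\phi_t|\le C(h^{-1}\log t+h/t)$ for $t\ge2$ and $0<h\le t/2$. Take $h=\frac12\sqrt{t\log t}$.

\medskip\noindent\emph{The functional.} We have
$$J(\phi)=\frac1{n!}\sum_{k=0}^{n-1}\int_M\phi\,\omega\wedge\chi_\phi^k\wedge\chi_0^{n-1-k}-nc\,I(\phi),$$
so $|J(\phi_t)|\le C\int\log y\,\lambda_t\le C$. Let $\phi'_t$ be the flow starting at any $\phi'\in\mathcal H$. By the maximum principle, $\phi_t'-\phi_t$ is bounded. The estimate for the time derivative applies to both flows, so by convexity $Q\le nc+o(1)$ on the segment joining $\phi_t$ to $\phi_t'$. Since $\int(Q-nc)\chi^n=0$, it follows that $\int|Q-nc|\chi^n=o(1)$ on this segment. Hence $J(\phi_t')-J(\phi_t)\to0$. As $J$ decreases along the flow,
$$J(\phi')\ge\lim_{t\to\infty}J(\phi_t)>-\infty.$$
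This proves (iii) and shows that the flow is minimizing.

\medskip\noindent\emph{Convergence.} Let $a(t)$ be the mean of $\phi_t$ with respect to $\omega^n$. It is bounded, by the estimates above. Liu \cite[Theorem 1.2]{L2} proved that $\phi_t-a(t)$ converges in $L^1(M)$ and in $C^\infty_{\rm loc}$ outside a proper analytic set $W$. We may assume that $W\supset\Sigma$. Then $|\phi_t|\le C\log x_W$, and (\ref{tail}) holds with $x_W$ in place of $y$.

So the integral of any fixed power of $\log x_W$ against $\lambda_t$ over $\{x_W\ge S\}$ tends to zero as $S\to\infty$, uniformly in $t$. It follows that $I(\phi_t-a(t))=-a(t)\int\chi_0^n/n!$ converges. Thus $a(t)$ converges, and so does $\phi_t$. The limit solves the equation because $\dot\phi\to0$, and it inherits the bounds $-C\log y\le\phi_\infty\le C$. The same tail estimate gives $\int_{M\setminus W}\chi_{\phi_\infty}^n=\int_M\chi_0^n$ and the stated convergence of integrals. \qed

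\section{Sharpness}

We use Zariski's construction with a nodal cubic. Flat line bundles on nodal curves that are not unitary were used as an obstruction to semipositivity by Koike \cite{Koi}.

\begin{theorem}
In every dimension $n\ge2$ there are semistable data $(M,\omega,\chi_0)$ and a divisor $D\subset M$ such that
$$\max_D\phi_t\le C-\frac1C\log(2+t),\qquad\phi_\infty\le C-\frac1C\log\big(2+|\log d(\cdot,D)|\big).$$
\end{theorem}

\begin{proof}
First let $n=2$. Blow up $\mathbb P^2$ at twelve distinct smooth points of an irreducible nodal cubic. Let $D$ be the strict transform of the cubic, $H$ the pull-back of a line, and $L=D+H$. Then $L\cdot D=0$, so $L$ is nef, and $L^2=4$. Choose a K\"ahler form $\omega$ with $[\omega]^2=4$, and a K\"ahler form $\chi_0\in[\omega]+c_1(L)$. Then $\mu(M)=1$ and every curve has slope at most $1$. So the classes are semistable, and $2\dot\phi=1-Q$.

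Let $\mathbb P^1\to D$ be the normalization, with $0$ and $\infty$ lying over the node. The pull-back of $L$ has a nowhere vanishing section $\sigma$, and $\sigma(0)/\sigma(\infty)$ is a well defined number. Moving one of the twelve points from $z$ to $z'$ multiplies this number by $(z/z')^{\pm1}$. We may therefore choose the points so that its modulus is not $1$.

Now $\chi_0-\omega$ is the Chern form of a metric on $L$. On $\mathbb P^1$ it equals $dd^cf$, where $f$ is a multiple of $\log|\sigma|^2$, so $f(0)\ne f(\infty)$. Put $F_t=f+\phi_t$ on $\mathbb P^1$. Then $F_t(0)-F_t(\infty)$ is a nonzero constant. Since $\chi_{\phi_t}\ge\omega/Q\ge(2-Q)\omega$,
\begin{equation}\label{curve}
dd^cF_t=\chi_{\phi_t}-\omega\ge2\dot F_t\,\omega.
\end{equation}
We also have $\chi_{\phi_t}\le Ce^{Ct}\omega$ on $M$, because $(\partial_t-\lt)\log\Lambda_\omega\chi\le C$; see \cite[section 2]{W}.

Let $\bar F$ be the average of $F_t$ over $[T,2T]$, for large $T$, and write $dd^c\bar F=g\omega$. Then $|g|\le e^{CT}$ and $\int g\omega=0$. Split Green's formula at distance $e^{-CT}$ from the pole and use (\ref{curve}). This gives
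$$|f(0)-f(\infty)|\le\operatorname{osc}\bar F\le CT\int|g|\,\omega+o(1)\le C\int(F_T-F_{2T})_+\,\omega+o(1).$$
On the other hand $\dot F_t\to0$ uniformly, so (\ref{curve}) shows that $F_t-\max F_t\to0$ in $L^1$. Hence $\max F_T-\max F_{2T}\ge1/C$ for all large $T$. Iterating proves the first inequality.

Let $W$ be as in section 5. The maximum principle, applied to the $(1+C\tau)$-subsolution $\phi_\infty-\tau x_W$ with $\tau\to0$, gives $\phi_\infty\le\phi_t+C$ for all $t$. The Laplacian bound gives $|\nabla\phi_t|\le Ce^{C_1t}$. At a point at distance $e^{-C_1t}$ from $D$ we therefore have $\phi_\infty\le\max_D\phi_t+C$. This proves the second inequality.

For $n>2$, take the product with $\mathbb P^{n-2}$ and add the Fubini--Study form to both $\omega$ and $\chi_0$. The flow is the pull-back of the flow on the surface, with time rescaled. It satisfies (ii) of the Corollary, so the product is semistable.
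\end{proof}

\end{document}
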